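\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\bD}{\bar{\mathsf{D}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\begin{document}
\title{Non-Gaussian Fluctuations in First-Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the central limit problem for first-passage percolation in every
dimension $d\ge2$, for a class of weights that includes the exponential and
uniform laws. We prove that the weight of the shortest non-contractible cycle
of the torus has no Gaussian limit along any subsequence. The same holds for
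the minimal surface when the weights are bounded above and away from zero.
For the point-to-point passage time along an axis, we prove that the central
limit theorem fails unless both the random and the non-random fluctuations are
$n^{o(1)}$. Nothing is assumed about the limit shape. The main tool is a
rigidity theorem for semiconcave Gaussian functionals, which we derive from
the quadratic variation of their martingales.
\end{abstract}
\maketitle

\section{Introduction}
Given i.i.d.\ nonnegative weights $\tau_e$ on the edges of a graph and a
family $\Gamma_n$ of edge sets, let
$S_n=\min_{\gamma\in\Gamma_n}\sum_{e\in\gamma}\tau_e$.
The central limit problem of first-passage percolation asks whether
\begin{equation}\label{clt}
 \frac{S_n-E[S_n]}{\sqrt{\Var S_n}}\Longrightarrow N(0,1).
\end{equation}
The classical case is the passage time $a_n=T(0,ne_1)$ on $\Z^d$; see
\cite{ADH}. Two other basic cases live on the torus $(\Z/n\Z)^d$: the
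circumference $c_n$ studied by Benjamini, Kalai and Schramm~\cite{BKS}, and
the periodic version $s_n$ of Kesten's minimal surface~\cite{K87}.

Gaussian limits are known in thin cylinders (Chatterjee and Dey~\cite{CD})
and, on the scale $\sqrt{\log n}$, in the critical planar model (Kesten and
Zhang~\cite{KZ}). For the usual models (\ref{clt}) is expected to fail, as it
does in solvable planar last-passage percolation~\cite{J}. Rigorous work on
them has concerned the size of the fluctuations. Logarithmic improvements of
the Poincar\'e bound are given in \cite{BKS} for paths and by Dembin and
Garban~\cite{DG} for surfaces. Basu, Sidoravicius and Sly~\cite{BSS} and
Armstrong and Bou-Rabee~\cite{AB} gain a power for rotationally invariant
models. Finer information has been obtained under hypotheses on the shape and
on the tails; see Alexander~\cite{A20} and, for last-passage percolation,
Ganguly and Hegde~\cite{GH}.

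We assume throughout that $d\ge 2$, that the law of $\tau_e$ has no atoms, and
that
\begin{equation}\label{H}
 \tau_e=\varphi(G_e),\qquad 0\le\varphi\in C^2(\R^k),\qquad
 \nabla^2\varphi\le A\,\mathrm{Id},
\end{equation}
where $A>0$ and the $G_e$ are independent standard Gaussian vectors. The
exponential law is obtained from $\varphi(x)=|x|^2/2$ on $\R^2$. The uniform
law on $[a,b]$ is obtained from $\varphi=a+(b-a)\Phi$, where $\Phi$ is the
normal distribution function.

Our first result answers the question on the torus. In every dimension,
\emph{(\ref{clt}) fails along every subsequence} for $c_n$, and also for $s_n$
if the weights are bounded above and away from zero. Our second result is
that, in every dimension, (\ref{clt}) for $a_n$ implies
\begin{equation}\label{sub}
 \Var a_n+\bigl(E[a_n]-\mu_1n\bigr)^2=O(n^{\varepsilon})
 \quad\text{for every }\varepsilon>0,
\end{equation}
where $\mu_1$ is the time constant. Thus a Gaussian limit is incompatible with
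fluctuations of polynomial size, even if that size is reached only along a
subsequence. We assume neither curvature of the limit shape nor the existence
of exponents. We do not exclude (\ref{sub}), so for $a_n$ our answer is
conditional.

Section~2 contains two inequalities for semiconcave functions, and Section~3
the rigidity theorem on which both results rest. The torus is treated in
Section~4 and the point-to-point passage time in Section~5.

\section{Semiconcave functions of a Gaussian vector}
Let $W$ be a Brownian motion in $\R^N$ with filtration $\{\mathcal F_t\}$. For
progressive processes put $(u,v)=E[\int_0^1u_t\cdot v_t\,dt]$ and
$\|v\|^2=(v,v)$.

\begin{definition}
A function $f:\R^N\to\R$ is \emph{$A$-semiconcave} if it is bounded below and
$f(x)-A|x|^2/2$ is concave. We use the same term for the variable $X=f(W_1)$.
\end{definition}

Such a function grows at most quadratically, and
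$|\nabla f|^2\le2A(f-\inf f)$ almost everywhere. The Clark--Ocone formula
gives $X=E[X]+\int_0^1m_t\cdot dW_t$ with
$m_t=E[\nabla f(W_1)|\mathcal F_t]$. We write
$\langle X\rangle=\int_0^1|m_t|^2dt$, so that $\Var X=E[\langle X\rangle]$.

\begin{example}\label{ex1}
A minimum of finitely many $A$-semiconcave functions is $A$-semiconcave. By
(\ref{H}), so is $S_n$ on any finite graph. A passage time on $\Z^d$ is the
limit, in every $L^p$, of the passage times inside large finite boxes. By this
approximation, Proposition~\ref{light} and Corollary~\ref{cor} below apply to
passage times on $\Z^d$ and to sums of boundedly many of them.
\end{example}

\begin{lemma}\label{shift}
If $f$ is $A$-semiconcave and $\|v\|<\infty$, then
\[
 E\Bigl[f\Bigl(W_1+\int_0^1v_t\,dt\Bigr)\Bigr]\le E[X]+(m,v)+\frac A2\|v\|^2 .
\]
\end{lemma}
\begin{proof}
At a point of differentiability,
$f(x+h)\le f(x)+\nabla f(x)\cdot h+A|h|^2/2$. Take $x=W_1$ and
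$h=\int_0^1v_t\,dt$, and use that $v$ is adapted.
\end{proof}

For concave functions, the next bound is due to Paouris and Valettas~\cite{PV}
up to a constant, and to Chen~\cite{C} in sharp form. The use of stochastic
control for such convexity properties goes back to Auffinger and
Chen~\cite{AC}.

\begin{proposition}\label{light}
If $X$ is $A$-semiconcave and $0<\lambda<1/A$, then
\[
 \log E[e^{\lambda(X-E[X])}]\le\frac{\lambda^2\Var X}{2(1-\lambda A)}.
\]
In particular, $\|X_+\|_p\le C_p(\|X\|_2+A)$ for every $p<\infty$.
\end{proposition}
\begin{proof}
The formula of Bou\'e and Dupuis~\cite{BD} states that for bounded Borel $\psi$,
\[
 \log E[e^{\psi(W_1)}]
 =\sup_v\Bigl\{E\Bigl[\psi\Bigl(W_1+\int_0^1v_t\,dt\Bigr)\Bigr]
 -\frac12\|v\|^2\Bigr\}.
\]
Let $\psi=\lambda(f\wedge H)$. By Lemma~\ref{shift}, the expression in braces
is at most $\lambda E[X]+\lambda\|m\|\|v\|-(1-\lambda A)\|v\|^2/2$. Maximize
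over $\|v\|$ and let $H\to\infty$. The last claim follows by taking
$\lambda^{-1}=2(\|X\|_2+A)$.
\end{proof}

\section{The rigidity of Gaussian limits}
In this section the dimension $N$ may depend on $n$.

\begin{theorem}\label{rigid}
Let $X_n=f_n(W_1)$ and $Y_n$ be $A_n$-semiconcave, where $A_n\to0$, and let
$|X_n-Y_n|\le M$. Suppose that $E[X_n]=0$, $X_n\Rightarrow N(0,\sigma^2)$ and
$E[X_n^2]\to\sigma^2$ for some $\sigma\ge0$. Then $\Var(X_n-Y_n)\to0$.
\end{theorem}
\begin{proof}
It suffices to prove that $\Var Y_n\to\sigma^2$. Indeed, this then applies to
$(X_n+Y_n)/2$ as well, and the parallelogram identity gives the result.

By Fatou's lemma and Proposition~\ref{light} for $Y_n$, for every $\lambda>0$,
\[
 \frac{\lambda^2\sigma^2}2\le\liminf\log E[e^{\lambda X_n}]
 \le2\lambda M+\frac{\lambda^2}2\liminf\Var Y_n .
\]
Letting $\lambda\to\infty$ gives $\liminf\Var Y_n\ge\sigma^2$.

For the upper bound,ix $\lambda,R>0$. Let $m$ be the integrand of $Y_n$, and put
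\[
 v_t=-\lambda m_t1_{\{\int_0^t|m_s|^2ds<R\}},\qquad
 b_n=E[\langle Y_n\rangle\wedge R],\qquad
 \tilde X_n=f_n\Bigl(W_1+\int_0^1v_t\,dt\Bigr).
\]
Then $\|v\|^2=\lambda^2b_n$ and $(m,v)=-\lambda b_n$. Lemma~\ref{shift} for
$Y_n$ gives
\begin{equation}\label{r1}
 -E[\tilde X_n]\ge\lambda b_n-2M-o(1).
\end{equation}
Let $Z=\exp(-\int v\cdot dW-\frac12\int|v|^2dt)$. Since
$\int|v|^2dt\le\lambda^2R$, we have $E[Z^{-1}]\le e^{\lambda^2R}$. By
Girsanov's theorem, $\tilde X_n$ has under $Z\,dP$ the law of $X_n$. Jensen's
inequality and the Cauchy--Schwarz inequality give, for $H>0$,
\begin{align*}
 \lambda E[(-\tilde X_n)\wedge H]
 &\le\log E[e^{\lambda((-X_n)\wedge H)}]+\frac{\lambda^2b_n}2
 \le\frac{\lambda^2(\sigma^2+b_n)}2+o(1),\\
 E[(-\tilde X_n-H)_+]&\le e^{\lambda^2R/2}\,\|(-X_n-H)_+\|_2 .
\end{align*}
The variables $X_n^2$ are uniformly integrable, so the last bound tends to
zero as $H\to\infty$, uniformly in $n$. Comparing with (\ref{r1}), we get
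$\limsup b_n\le\sigma^2+4M/\lambda$. Hence $\limsup b_n\le\sigma^2$ for every
$R$.

It remains to see that the $\langle Y_n\rangle$ are uniformly integrable.
Write $Y_n=Y'+Y''$ with $|Y'|\le H$ and $\|Y''\|_2$ small, uniformly in $n$.
The quadratic variations of the associated martingales satisfy
$\langle Y_n\rangle\le2\langle Y'\rangle+2\langle Y''\rangle$. The first term
is bounded in $L^2$ by the Burkholder--Davis--Gundy inequality, and the second
is small in $L^1$.
\end{proof}

For a minimization problem, this says that a constraint which is cheap with
positive probability has an asymptotically deterministic cost.

\begin{corollary}\label{cor}
Let $S_n\le U_n$ be $A$-semiconcave for a fixed $A$, and let $q_n\to\infty$.
Suppose that $(S_n-E[S_n])/q_n$ converges, together with its variance, to a
possibly degenerate normal law. If $\liminf P(U_n-S_n\le Mq_n)>0$ for some
$M\ge0$, then there are constants $u_n\in[0,M]$ such that
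$(U_n-S_n)/q_n-u_n\to0$ in probability.
\end{corollary}
\begin{proof}
The variable $U_n\wedge(S_n+(M+1)q_n)$ is $A$-semiconcave. By
Theorem~\ref{rigid}, the variance of $V_n=((U_n-S_n)/q_n)\wedge(M+1)$ tends to
zero. The hypothesis then forces $\limsup E[V_n]\le M$. Take
$u_n=E[V_n]\wedge M$.
\end{proof}

\section{The minimal cycles and surfaces of a torus}
Let $\Gamma_n$ be a nonempty, translation invariant family of nonempty edge
sets of $(\Z/n\Z)^d$. The minimizer $\gamma_n$ is almost surely unique. Let
$\tau_*$ be the minimum of the support of $\tau_e$.

\begin{proposition}\label{general}
Suppose that for some $\delta>0$ the following hold.
\begin{enumerate}
\item[(i)] For all large $n$, with probability at least $\delta$, no edge of
$\gamma_n$ has an endpoint in $[0,\delta n]^d$.
\item[(ii)] With probability tending to one, at least half of the edges of
$\gamma_n$ have weight at least $\tau_*+2\delta$.
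\end{enumerate}
Then (\ref{clt}) fails along every subsequence.
\end{proposition}
\begin{proof}
Suppose that (\ref{clt}) holds along a subsequence. We may assume that
$\sigma_n=\sqrt{\Var S_n}$ either tends to infinity or is bounded.

Let $\sigma_n\to\infty$. Cover the torus by a bounded number of translates
$\Lambda_i$ of the cube in (i). Let $U_n^i$ be the minimum over those members
of $\Gamma_n$ that do not touch $\Lambda_i$. Then $P(U^i_n=S_n)\ge\delta$. By
Corollary~\ref{cor} with $M=0$, $(U_n^i-S_n)/\sigma_n\to0$ in probability.
Hence resampling any set of edges touching $\Lambda_i$ changes
$\tanh((S_n-E[S_n])/\sigma_n)$ by $o(1)$ in $L^2$. Partition the edges into
boundedly many such sets. By the Efron--Stein inequality, the variance of this
variable tends to zero, which contradicts (\ref{clt}).

Now let $\sigma_n\le C$, and put $p=P(\tau_e\le\tau_*+\delta)>0$. Lowering the
weight of an edge of $\gamma_n$ does not change $\gamma_n$. So by resampling
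the edge $e$ we get
\[
 p\,E\bigl[|\gamma_n|^{-1};\,S_n\le t,\ e\in\gamma_n,\
 \tau_e\ge\tau_*+2\delta\bigr]
 \le E\bigl[|\gamma_n|^{-1};\,S_n\le t-\delta,\ e\in\gamma_n\bigr].
\]
Summing over $e$ and using (ii) gives
$P(S_n\le t-\delta)\ge\frac p2P(S_n\le t)-o(1)$, uniformly in $t$. By
(\ref{clt}), $\Phi(-z-\delta/C)\ge\frac p2\Phi(-z)$ for all $z$. This is false
for large $z$.
\end{proof}

The circumference $c_n$ is the minimum over the non-contractible self-avoiding
cycles. To define $s_n$, let $\Sigma$ be the set of edges joining $\{x_1=0\}$
to $\{x_1=1\}$. Then $s_n$ is the minimum over the sets
$\Sigma\,\triangle\,\partial U$, where $U$ is any set of vertices and
$\partial U$ is its edge boundary. It is the energy of the domain wall in a
random ferromagnet that is antiperiodic in the first direction. Both families
are translation invariant.

\begin{theorem}\label{torus}
For $S_n=c_n$, (\ref{clt}) fails along every subsequence. If
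$a\le\tau_e\le b$ for some $0<a<b<\infty$, the same is true for $S_n=s_n$.
\end{theorem}
\begin{proof}
Call two edges adjacent if their distance is at most one. There are at most
$n^dC^k$ connected sets of $k$ edges. Since the weights have no atoms, a union
bound gives $\delta_0>0$ with the following property. With probability tending
to one, in every connected set of at least $n$ edges, at least half of the
weights exceed $\tau_*+2\delta_0$.

This proves (ii) for cycles. A connected component of the minimal surface
contains an even number of edges of each plaquette. It is not of the form
$\partial U$, since it could then be removed. Hence for some coordinate
direction it meets each of the $n^{d-1}$ straight loops an odd number of
times. So it has at least $n$ edges, and (ii) holds for surfaces too.

Put $j=1$ for cycles and $j=d-1$ for surfaces. Comparison with a flat
competitor shows that $|\gamma_n|\le Cn^j$ with probability tending to one.
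Let $\Lambda_r$ be the cube of radius $r$ around an endpoint of an edge of
$\gamma_n$. We claim that $\gamma_n$ has at least $cR^j$ edges in $\Lambda_R$
for $1\le R\le n/4$.

For cycles this is clear. For surfaces, $\Lambda_R$ splits into two sets
$V^\pm$, both meeting $\Lambda_1$, such that the edges of $\gamma_n$ in
$\Lambda_R$ are those joining $V^+$ to $V^-$. Let $U=V^+\cap\Lambda_r$ and
$v_r=|U|$. For $r<R$, comparison with $\gamma_n\triangle\,\partial U$ gives
\[
 a\,|\partial U\cap\gamma_n|\le b\,|\partial U\setminus\gamma_n|
 \le b\,(v_{r+1}-v_r).
\]
By the isoperimetric inequality, $v_{r+1}-v_r\ge cv_r^{1-1/d}$. Hence
$|V^+|\ge cR^d$, and likewise $|V^-|\ge cR^d$. The isoperimetric inequality in
the cube now proves the claim.

Thus if $\gamma_n$ touches $[0,\delta n]^d$, it has at least $c(\delta n)^j$
edges in $[-\delta n,2\delta n]^d$. By translation invariance, the expected
number of such edges on the event $\{|\gamma_n|\le Cn^j\}$ is at most
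$C\delta^dn^j$. So the probability of touching is at most
$C\delta^{d-j}+o(1)$, and (i) holds for small $\delta$.
\end{proof}

\section{Application to the point-to-point passage time}
Let $T$ be the passage time on $\Z^d$. Its time constant $\mu$ is a norm that
is invariant under signed permutations of the coordinates, and
$E[T(0,x)]\ge\mu(x)$. Put $\mu_1=\mu(e_1)$. The weights have an exponential
moment and no atoms. So geodesics exist and the shape theorem holds~\cite{ADH},
and the bounds of Kesten~\cite{K93} on the variance and of
Alexander~\cite{A97} on the mean imply
\begin{equation}\label{KA}
 \|T(0,x)-\mu(x)\|_2\le C(1+|x|)^{2/3}.
\end{equation}

\begin{theorem}\label{ptp}
If (\ref{clt}) holds for $a_n=T(0,ne_1)$, then (\ref{sub}) holds.
\end{theorem}

Assuming that (\ref{sub}) fails, we select scales on which $T$ can be
rescaled nontrivially. We then show that (\ref{clt}) makes the rescaled metric
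deterministic, and that this contradicts the choice of the scale.

We extend $T$ to $\R^d$ by rounding. The lattice symmetries then hold up to
errors that are bounded in every $L^p$ and are negligible below. Put
\[
 D(x,x')=T(x,x')-\mu_1(x'_1-x_1),\qquad \rho(x)=\mu(x)-\mu_1x_1 .
\]
For a path $\pi$ from $x$ to $x'$, define $D(\pi)$ in the same way from the
weight of $\pi$. The function $D$ satisfies the triangle inequality, and $\rho$
is nonnegative and sublinear.

For $\kappa>0$ define $\theta(\kappa)>0$ by
$\rho(e_1+\theta(\kappa)e_2)=\kappa$. The function $\theta$ is increasing, and
\begin{equation}\label{theta}
 \kappa/\mu_1\le\theta(\kappa)\le1+\kappa/\mu_1,\qquad
 \theta(c\kappa)\ge c\,\theta(\kappa)\quad(0<c\le1).
\end{equation}
Let $K(\kappa)=\{(t,y)\in\R\times\R^{d-1}:20|y|_1\le\theta(\kappa)t\}$. By
convexity and symmetry, $\rho(t,y)\le\kappa t/20$ on this cone. Define
\[
 Q_n=1\vee\sup\bigl\{q>0:\ \|D(0,x)\|_2\ge q
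 \text{ for some }x\in K(q/n)\text{ with }x_1\le n\bigr\}.
\]
By (\ref{KA}) and (\ref{theta}),
$\|a_n-\mu_1n\|_2\le Q_n\le Cn^{2/3}$. The definition also gives
\begin{equation}\label{Qm}
 \|D(0,x)\|_2\le(\kappa m)\vee Q_m\qquad(x\in K(\kappa),\ x_1\le m).
\end{equation}

Suppose from now on that (\ref{sub}) fails. Then $Q_n/n^\alpha$ is unbounded
for some $\alpha\in(0,1/2)$. Put $\beta=3/4$, and call $n$ \emph{good} if
\[
 Q_m\le Q_n\max\{(m/n)^\alpha,(m/n)^\beta\}\qquad\text{for all }m\ge1 .
\]
There are infinitely many good $n$. Indeed, if $n_0$ maximizes $Q_m/m^\alpha$
over $m\le n_0$, then a maximizer of $Q_m/m^\beta$ over $m\ge n_0$ is good.

Call a pair $(N,q)$ \emph{regular} if $q\le N$ and $Q_m\le(m/N)^\alpha q$ for
$1\le m\le N$. In particular, $q\ge N^\alpha$. If $n$ is good and large, then
$(kn,k^\beta Q_n)$ is regular for every integer $k\ge1$. For a regular pair we
use the rescaling
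\[
 \iota(t,y)=\bigl(Nt,\,N\theta(q/N)y\bigr),\qquad
 \D(z,z')=D(\iota z,\iota z')/q,\qquad \D(\pi)=D(\pi)/q,
\]
and the cone $K=\{(t,y):20|y|_1\le t\}$. If $z'-z=(t,y)\in K$ and $t\le1$,
then (\ref{Qm}) and Proposition~\ref{light} give
\begin{equation}\label{cone}
 \|\D(z,z')\|_2+\|\D(z,z')_+\|_p\le C_p(t+1/N)^\alpha .
\end{equation}
For $t>1$, subdivision gives $\|\D(z,z')_+\|_p\le C_pt$.

Fix $p>d/\alpha$ and $L=20d$. For a cube
$B=c+[-\varepsilon,\varepsilon]^d$ put $B^\pm=c\pm L\varepsilon e_1$ and
\[
 \omega(B)=\sup_{z\in B}\D(B^-,z)_++\sup_{z\in B}\D(z,B^+)_+ .
\]
The following chaining argument is adapted from \cite{AB}.

\begin{lemma}\label{chain}
For every regular pair and $1/N\le\varepsilon\le2$,
$\|\omega(B)\|_p\le C\varepsilon^\alpha$.
\end{lemma}
\begin{proof}
Divide $B$ dyadically until the half-side $\varepsilon_j=2^{-j}\varepsilon$
lies in $[1/N,2/N)$. If $B_1$ is a child of a cube $B_0$ of generation $j$,
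then $B_1^--B_0^-$ lies in $K$ and has first coordinate $O(\varepsilon_j)$. By
(\ref{cone}), the maximum of $\D(B_0^-,B_1^-)_+$ over these pairs has $L^p$
norm at most $C2^{jd/p}\varepsilon_j^\alpha$.

If $B_0$ belongs to the last generation, then $\iota B_0$ lies within a
bounded distance of $\iota B_0^-$. Since $1/q\le\varepsilon_j^\alpha$, the last
step obeys the same bound. Summing over $j$ bounds the first supremum, and the
second is symmetric.
\end{proof}

\begin{lemma}\label{tail}
Let $n$ be good and large, and use the pair $(n,Q_n)$. Let $Y^*$ be the
maximum of $\D(\pi)_-$ over the paths in $\iota[-1,1]^d$. Then
$P(Y^*>t)\le Ct^{-d-1/3}$, where $C$ does not depend on $n$.
\end{lemma}
\begin{proof}
First use the pair $(kn,k^\beta Q_n)$ and a cube $B$ with
$\varepsilon=1/(2L)$. For $z,z'\in B$,
\[
 \D(z,z')\ge\D(B^-,B^+)-\omega(B),
\]
and the right side is bounded in $L^2$. So with probability at least $1/2$,
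every path in the corresponding lattice box has $D(\pi)\ge-Ck^\beta Q_n$.

By (\ref{theta}), for $k\ge k_0$ this box contains at least
$ck^{1+\beta(d-1)}$ disjoint lattice translates of the box that defines $Y^*$.
By independence, $P(Y^*>Ck^\beta)\le Ck^{-1-\beta(d-1)}$.
\end{proof}

Now assume (\ref{clt}) for $a_n$. We use the pair $(n,Q_n)$ and let
$n\to\infty$ along good values, so that $Q_n\to\infty$, $Q_n=o(n)$, and the
mesh of the rescaled lattice tends to zero. We write $\bD=\D-E[\D]$, and
$X\approx X'$ means $\|X-X'\|_2\to0$.

For an integer $k\ge1$, the variable $\D(0,ke_1)$ has a nonnegative mean, and
its positive part is bounded in $L^1$. So it is bounded in $L^1$, and by
(\ref{clt}) its variance is bounded. Passing to a subsequence, we may assume
the following.
\begin{itemize}
\item For each $k$, $\bD(0,ke_1)$ converges, together with its variance, to a
possibly degenerate normal law.
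\item For each $x\in\Q^d$, the law of $\D(0,x)$ converges on
$[-\infty,\infty]$.
\end{itemize}
Call $x\in\Q^d$ \emph{finite} if this limit is not the point mass at
$+\infty$. Every rational point of $K$ is finite. A finite $x$ has $x_1\ge0$,
because $T\ge0$ and $Q_n=o(n)$.

\begin{lemma}\label{ui}
For a bounded sequence $z_n$, the variables $(\D(0,z_n)_-)^2$ are uniformly
integrable. If $\D(0,z_n)$ is tight, then so are the variables $\D(0,z_n)^2$.
Moreover, $\D(0,x)$ is tight for every finite $x$.
\end{lemma}
\begin{proof}
Choose $k$ with $ke_1-z_n\in K$. The first claim follows from
$\D(0,z_n)\ge\D(0,ke_1)-\D(z_n,ke_1)$.

Let $X_n=\D(0,z_n)$ be tight. By Proposition~\ref{light},
$\|(X_n)_+\|_4\le C(\|X_n\|_2+1)$. If $\|X_n\|_2\to\infty$ along a
subsequence, then $X_n/\|X_n\|_2$ tends to zero in probability and has
uniformly integrable squares, which is impossible. So $\|X_n\|_2$ is bounded,
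and the second claim follows.

Let $x$ be finite and let $k>2x_1$. Consider
\[
 U=\D(0,x)+\D(x,2x_1e_1)+\D(2x_1e_1,ke_1)\ge\D(0,ke_1).
\]
By symmetry and the Harris inequality, the three terms are all below some
constant with probability bounded away from zero. Since $\D(0,ke_1)$ is tight,
Corollary~\ref{cor} applies and shows that $U$ is tight. The negative parts of
its terms are tight, so each term is tight.
\end{proof}

Put $h(x)=\lim E[\D(0,x)]$ if $x$ is finite, and $h(x)=\infty$ otherwise. We
have
\begin{equation}\label{coerc}
 h(x)\ge|x|_\infty-x_1\ge0 .
\end{equation}
Indeed, $h(x)\ge\limsup\rho(\iota x)/Q_n\ge0$. If $x=(t,y)$ with
$r=|y|_\infty>t$, then symmetry and sublinearity give
$\rho(\iota x)\ge\rho(\iota(re_1+re_2))=rQ_n$.

Geodesics do not backtrack macroscopically. To see this, let $x$ be finite and
apply the shape theorem at both endpoints of the geodesic from $0$ to
$\iota x$. With probability tending to one, all its vertices $u$ satisfy
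$\mu(u)+\mu(\iota x-u)\le\mu_1nx_1+o(n)$. Since $\mu(u)\ge\mu_1|u_1|$, it
follows that
\begin{equation}\label{back}
 -o(n)\le u_1\le nx_1+o(n).
\end{equation}

\begin{lemma}\label{time}
For finite $x$ and $z\in\Q^d$,
$\bD(z,z+x)\approx\bD(z_1e_1,(z_1+x_1)e_1)$.
\end{lemma}
\begin{proof}
If $x$ and $x'$ are finite, then so is $x+x'$. Choose $k$ with
$ke_1-x-x'\in K$. Apply Corollary~\ref{cor} to the passage time from $0$ to
$ke_1$, constrained once to pass through $x$ and $x+x'$, and once to pass
through $x+x'$ only. Subtracting, and using Lemma~\ref{ui} and translation
invariance, we get
\begin{equation}\label{cocycle}
 \bD(z,z+x+x')\approx\bD(z,z+x)+\bD(z+x,z+x+x').
\end{equation}

Let $t=x_1$, take a rational $\varepsilon\in(0,1)$, and put
$w=(2t+\varepsilon)e_1$. Define
\[
 Z=\bD(0,x)-\bD(0,te_1),\qquad
 Z'=\bD(x+\varepsilon e_1,w)-\bD((t+\varepsilon)e_1,w).
\]
Expand $\bD(0,w)$ by (\ref{cocycle}) in two ways: through $x$ and
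$x+\varepsilon e_1$, and through $te_1$ and $(t+\varepsilon)e_1$. By
(\ref{cone}), $\limsup\|Z+Z'\|_2\le C\varepsilon^\alpha$. By (\ref{back}), with
probability tending to one, $Z$ and $Z'$ agree with functions of the weights
in two disjoint half-spaces. So $E[ZZ']\to0$ by Lemma~\ref{ui}. Since
$\varepsilon$ is arbitrary, $Z\approx0$.

This proves the lemma for $z$ on the axis. For general $z$, choose $k$ with
$z+ke_1\in K$. Write $\bD(z,z+x)\approx\bD(-ke_1,z+x)-\bD(-ke_1,z)$, apply the
case just proved to both terms, and use (\ref{cocycle}) again.
\end{proof}

\begin{lemma}\label{determ}
For all $x,z\in\Q^d$, $\D(z,z+x)\to h(x)$ in probability.
\end{lemma}
\begin{proof}
Let $R$ be a large integer, and suppose that the rescaled geodesic from $0$ to
$e_1$ reaches $\{|y|_\infty\ge R\}$. By (\ref{back}), it then meets a cube
$B=(0,y)+[-2,2]^d$ with $y\in\Z^{d-1}$ and $|y|_\infty=R$. This implies
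\[
 \D(0,e_1)\ge\D(0,B^+)+\D(B^-,e_1)-\omega(B).
\]
By Lemma~\ref{time} and (\ref{coerc}), with probability tending to one, for
all these cubes the right side is at least
\[
 2R-C+\bD(0,2Le_1)+\bD(-2Le_1,e_1)-\max_B\omega(B).
\]
This bound also holds if $B^+$ or $e_1-B^-$ is not finite, since the
corresponding term then tends to $+\infty$. By Lemma~\ref{chain},
$\|\max_B\omega(B)\|_p\le CR^{d/p}\le CR^{1/2}$. Hence the geodesic reaches
$\{|y|_\infty\ge R\}$ with probability at most $CR^{-1/2}+o(1)$.

It follows that, outside an event of probability $CR^{-1/2}+o(1)$, the
variables $\bD(0,e_1)$ and $\bD(3Re_2,3Re_2+e_1)$ agree with two independent
variables. But their difference tends to zero by Lemma~\ref{time}. Taking $R$
large, we see that their normal limit is degenerate, so $\bD(0,e_1)\approx0$.

By (\ref{cocycle}), $\bD(0,te_1)+\bD(te_1,ke_1)\approx0$ for rational
$t\in[0,k]$. The two terms have nonnegative covariance by the Harris
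inequality, so both tend to zero. Lemma~\ref{time} completes the proof.
\end{proof}

In particular, $h$ is subadditive and invariant under signed permutations of
$x_2,\dots,x_d$. We next compare it with the time constant. The counting below
is the standard one for greedy lattice animals~\cite{CGGK}, in the form with
order statistics used in \cite{AB}.

\begin{lemma}\label{animal}
Let $f$ be linear, and suppose that $f\le h$ at all rational points of a
neighborhood of $0$. Then $f(e_1)\le0$ and $f(e_1+e_2)\le1$.
\end{lemma}
\begin{proof}
Put $g(x)=f(x)\vee(|x|_\infty-x_1)$. By (\ref{coerc}), there is
$\eta\in(0,1/3)$ such that $g\le h$ on $\Q^d\cap[-7\eta,7\eta]^d$. For a
rescaled path $\pi$ from $z$ to $z'$, put $Y(\pi)=(g(z'-z)-\D(\pi))_+$. Let $Y$
be the maximum of $Y(\pi)$ over the paths in $[-3\eta,3\eta]^d$.

Cover this box by $O(\varepsilon^{-d})$ rational cubes of small half-side
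$\varepsilon$. If $z\in B_0$ and $z'\in B_1$, then
\[
 \D(\pi)\ge\D(B_0^-,B_1^+)-\omega(B_0)-\omega(B_1).
\]
By Lemma~\ref{determ}, $Y\le C\varepsilon+2\max_B\omega(B)$ with probability
tending to one. The maximum has $L^p$ norm $O(\varepsilon^{\alpha-d/p})$, so
$Y\to0$ in probability. Put $r=d+1/4$. Since $Y\le C+Y^*$, Lemma~\ref{tail}
gives $\delta_n:=\|Y\|_r+1/n\to0$.

Fix a large $n$ and $x\in\{e_1,e_1+e_2\}$, and let $M\to\infty$. Cut the
rescaled geodesic from $0$ to $Mx$ each time it reaches $\ell^\infty$-distance
$\eta$ from the previous cut. This gives edge-disjoint paths
$\pi_1,\dots,\pi_m$. Label $\pi_i$ by a point $v_i\in\Z^d$ such that
$\eta v_i$ is nearest to its start. Then $v_1=0$ and
$|v_{i+1}-v_i|_\infty\le3$, and $\pi_i$ lies in a lattice translate of
$[-3\eta,3\eta]^d$ determined by $v_i$.

Suppose that $m\le\ell$ and that $k$ of the numbers $Y(\pi_i)$ exceed $t$.
Their labels form a sequence whose increments, starting from $0$, have total
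$\ell^1$-length at most $3d\ell$. There are at most $(C\ell/k)^{dk}$ such
sequences. The $k$ decreasing events attached to the labels occur disjointly,
and each has probability at most $(\delta_n/t)^r$. By the van den Berg--Kesten
inequality, the probability that this happens for some such sequence is at
most
\[
 \bigl((C\ell/k)^d(\delta_n/t)^r\bigr)^k .
\]
Fix $\zeta\in(d/r,1)$. For $t=C'\delta_n(\ell/k)^\zeta$ with $C'$ large, this
bound is at most $2^{-k}(k/\ell)^{r\zeta-d}$, which is summable over
$k\le\ell$ and dyadic $\ell$. Take a dyadic $\ell\in[m,2m)$ and apply the
Borel--Cantelli lemma. Almost surely, for large $M$, the $k$th largest of the
$Y(\pi_i)$ is at most $C'\delta_n(\ell/k)^\zeta$ for all $k$. Hence
$\sum_iY(\pi_i)\le C\delta_nm$.

The two terms in the definition of $g$ now give
\[
 \D(0,Mx)\ge(m-1)\eta-M-1-C\delta_nm,\qquad
 \D(0,Mx)\ge Mf(x)-C-C\delta_nm .
\]
Also $\D(0,Mx)/M\to\rho(\iota x)/Q_n$, which equals $0$ for $x=e_1$ and $1$
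for $x=e_1+e_2$. If $C\delta_n\le\eta/2$, the first inequality gives
$m\le5M/\eta$ for large $M$. The second then gives
$f(x)\le\rho(\iota x)/Q_n+5C\delta_n/\eta$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ptp}]
We derive a contradiction from the standing assumptions.

Let $\delta>0$. By Lemma~\ref{animal} with $f(x)=\delta x_1$, there are
arbitrarily small rational $x$ with $h(x)<\delta x_1$. Then $x_1>0$, and adding
to $x$ its reflection in the first axis gives $h(2x_1e_1)\le2\delta x_1$. By
subadditivity and (\ref{cone}), $h(te_1)\le\delta t+Cx_1^\alpha$ for rational
$t\ge0$. Hence $h(te_1)=0$.

By Lemma~\ref{animal} with $f(x)=3x_2-x_1$, there are arbitrarily small
rational $x$ with $0\le x_1<3x_2$ and $h(x)<3x_2$. Put $b=2x_2$. Add to $x$ the
vector $(x_1,x_2,-x_3,\dots,-x_d)$ and a positive multiple of $e_1$ to get
$h(3be_1+be_2)\le3b$. By symmetry and subadditivity, for arbitrarily small
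rational $b>0$,
\begin{equation}\label{final}
 h(t,y)\le3|y|_1\qquad(y\in b\Z^{d-1},\ t\in\Q,\ t\ge3|y|_1).
\end{equation}

By the definition of $Q_n$, there are points $z_n\in K$ with first coordinate
at most one and
\begin{equation}\label{half}
 \|\D(0,z_n)\|_2\ge1/2 .
\end{equation}
We may assume that $z_n\to z=(t,y)$. Then $t>0$ by (\ref{cone}), and
$3|y|_1\le3t/20$. For small $\varepsilon>0$, choose rational points $z^\pm$
such that $z-z^-$ and $z^+-z$ lie in the interior of $K$ and have first
coordinates at most $\varepsilon$. By (\ref{final}) we can arrange that
$h(z^-)\le1/5$. Now
\[
 \D(0,z^+)-\D(z_n,z^+)\le\D(0,z_n)\le\D(0,z^-)+\D(z^-,z_n).
\]
Apply Lemma~\ref{determ} and (\ref{cone}), and let $\varepsilon\to0$. The
distance from $\D(0,z_n)$ to $[0,1/5]$ tends to zero in probability. By
Lemma~\ref{ui}, $\limsup\|\D(0,z_n)\|_2\le1/5$, which contradicts
(\ref{half}).
\end{proof}

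\begin{thebibliography}{99}
\bibitem{A97}
Alexander, K.S. (1997). Approximation of subadditive functions and convergence
rates in limiting-shape results. {\it Ann. Probab.} 25, 30--55.

\bibitem{A20}
Alexander, K.S. (2020). Uniform fluctuation and wandering bounds in first
passage percolation. arXiv:2011.07223.

\bibitem{AB}
Armstrong, S. and Bou-Rabee, A. (2026). Fluctuation bounds for rotationally
invariant first-passage percolation. arXiv:2610.42124.

\bibitem{AC}
Auffinger, A. and Chen, W.-K. (2015). The Parisi formula has a unique
minimizer. {\it Comm. Math. Phys.} 335, 1429--1444.

\bibitem{ADH}
Auffinger, A., Damron, M. and Hanson, J. (2017). {\it 50 Years of
First-Passage Percolation}. American Mathematical Society.

\bibitem{BSS}
Basu, R., Sidoravicius, V. and Sly, A. (2026). Rotationally invariant first
passage percolation: Breaking the $n/\log n$ variance barrier.
arXiv:2604.01214.

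\bibitem{BKS}
Benjamini, I., Kalai, G. and Schramm, O. (2003). First passage percolation has
sublinear distance variance. {\it Ann. Probab.} 31, 1970--1978.

\bibitem{BD}
Bou\'e, M. and Dupuis, P. (1998). A variational representation for certain
functionals of Brownian motion. {\it Ann. Probab.} 26, 1641--1659.

\bibitem{CD}
Chatterjee, S. and Dey, P.S. (2013). Central limit theorem for first-passage
percolation time across thin cylinders. {\it Probab. Theory Related Fields}
156, 613--663.

\bibitem{C}
Chen, W.-K. (2023). A Gaussian convexity for logarithmic moment generating
functions with applications in spin glasses. arXiv preprint.

\bibitem{CGGK}
Cox, J.T., Gandolfi, A., Griffin, P.S. and Kesten, H. (1993). Greedy lattice
animals I: Upper bounds. {\it Ann. Appl. Probab.} 3, 1151--1169.

\bibitem{DG}
Dembin, B. and Garban, C. (2023). Superconcentration for minimal surfaces in
first passage percolation and disordered Ising ferromagnets. arXiv:2301.11248.

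\bibitem{GH}
Ganguly, S. and Hegde, M. (2023). Optimal tail exponents in general last
passage percolation via bootstrapping \& geodesic geometry. {\it Probab.
Theory Related Fields} 186, 221--284.

\bibitem{J}
Johansson, K. (2000). Shape fluctuations and random matrices. {\it Comm. Math.
Phys.} 209, 437--476.

\bibitem{K87}
Kesten, H. (1987). Surfaces with minimal random weights and maximal flows: a
higher dimensional version of first-passage percolation. {\it Illinois J.
Math.} 31, 99--166.

\bibitem{K93}
Kesten, H. (1993). On the speed of convergence in first-passage percolation.
{\it Ann. Appl. Probab.} 3, 296--338.

\bibitem{KZ}
Kesten, H. and Zhang, Y. (1997). A central limit theorem for ``critical''
first-passage percolation in two dimensions. {\it Probab. Theory Related
Fields} 107, 137--160.

\bibitem{PV}
Paouris, G. and Valettas, P. (2018). A Gaussian small deviation inequality for
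convex functions. {\it Ann. Probab.} 46, 1441--1454.
\end{thebibliography}
\end{document}
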